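\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\title{Movement and Regret in Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study prediction with expert advice when the experts are the points of a metric space and the learner pays for the distance it moves. The optimal regret is known when all distances are equal. Under bandit feedback it is known for every metric, up to logarithmic factors. Under full information, the known general bounds use only the diameter of the space and its number of points.

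We determine the full-information minimax regret for every $n$-point metric and every horizon $T$, up to a universal constant. It is $\min\{T,\sqrt{T(\Gamma_{2/3}+\ln n)}\}$, where $\Gamma_p$ is a majorizing measure functional that adds up the contributions of the distance scales in $\ell_p$. A polynomial-time algorithm attains this bound.

We also determine the optimal regret in terms of the loss of the best expert, both for experts and for metrical task systems. It is governed by a different functional, $\Gamma_{1/2}$. Thus, in contrast with the uniform metric, the horizon cannot in general be replaced by the loss of the best expert at the price of a constant factor.
\end{abstract}

\section{Introduction}

We consider a learner that repeatedly chooses one of $n$ actions and then observes the losses of all of them. Changing actions is costly, and some changes cost more than others. A server may be moved across a rack or across a continent, and a data structure may be adjusted locally or rebuilt. These costs form a metric on the actions. The learner wants its total loss plus its total movement to be close to the loss of the best fixed action.

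When every change costs the same amount $D\ge1$, the problem is well understood. The optimal regret over $T$ rounds is of order $\sqrt{DT\ln n}$ for large $T$ \citep{KV05,GVW10,DLN15}. \citet{BB00} gave the corresponding small-loss guarantee and used it to combine online algorithms, and \citet{AT18} studied switching budgets. For a general metric, the standard remedy is to charge every move the diameter. This is how \citet{DM19}, for example, obtain their regret bounds for metrical task systems. The remedy is wasteful already for points on a line.

\paragraph{\bf A guarantee for each metric.}
One would like to know the optimal regret for the metric at hand. \citet{KLM17} answered this question for bandit feedback, up to logarithmic factors, in terms of covering numbers. The full-information counterpart has, to our knowledge, remained open. It calls for a finer answer, because here the entire dependence on the number of actions is logarithmic.

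For an $n$-point metric space $(X,d)$ and $p\in[1/2,1]$, define
\begin{equation}\label{eq:gamma}
\Gamma_p=\Gamma_p(X,d)=\inf_{\mu}\ \max_{x\in X}\left(\int_0^\infty\Big(r\ln\frac1{\mu(B(x,r))}\Big)^{p}\,\frac{dr}{r}\right)^{1/p}.
\end{equation}
Here $\mu$ ranges over probability measures on $X$ and $B(x,r)$ is the closed ball. After a change of variables, $\Gamma_p^p$ is a constant multiple of the majorizing measure functional $\gamma_{1/p}$ of the metric $d^p$ \citep[see][]{Tal87,Tal92}.

{\em We show that for every finite metric and every horizon, the minimax regret is $\min\{T,\sqrt{T(\Gamma_{2/3}+\ln n)}\}$ up to a universal constant. Both the upper and the lower bound hold metric by metric, and the algorithm runs in polynomial time.}

Chaining has been used in online learning when the metric constrains the losses, so that nearby experts perform similarly \citep{CL99,KSU19}. Our losses are arbitrary. The metric enters only through the price of moving, and the functional that results is not the usual $\gamma_2$.

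\paragraph{\bf Challenges.}
A metric has many distance scales, and one loss vector can push the learner to move at all of them. Analyzing the scales separately and adding the results overestimates the regret. Keeping only the worst scale underestimates it. Moreover, the scales that matter differ from one part of the space to another, so covering numbers do not determine the answer (Example~\ref{ex:tower}).

The lower bound has a difficulty of its own. Losses that favor one far-away region must persist for a long time, or the best expert gains too little. But persistent losses are predictable, and the learner must be unable to profit from predictions at any combination of scales. All the scales must also fit into the range $[0,1]$.

\paragraph{\bf Our techniques.}
The learner arranges the points in a tree and runs exponential weights at each node. As \citet{KLM17} observed, a tree that dominates the metric suffices, because the comparator does not move. Our potential is a weighted conditional entropy, of the kind introduced for task systems by \citet{CL19}; see also the nested exponential weights of \citet{MMRZ22}. What is new is the choice of weights and the analysis of movement.

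Suppose that the $k$th node on a path has diameter $\Delta_k$ and $N_k$ children, and put $z_k=\Delta_k\ln N_k$. If we allow this node a share $\theta_k$ of the movement, it contributes regret proportional to $z_k/\theta_k$. The conditional mean losses along a random path form a bounded martingale. Its increments are orthogonal, so the shares need only satisfy $\sum_k\theta_k^2\le1$. Under this constraint the minimum of $\sum_kz_k/\theta_k$ is $(\sum_kz_k^{2/3})^{3/2}$. This is the origin of the exponent $2/3$.

For the lower bound we let the losses be a stopped martingale along a tree of well-separated sets. Each node refreshes its random signs on its own time scale. The predictable part of the future loss is then a Lipschitz function on the space, so no move can pay for itself. A greedy partition in the style of \citet{Tal92} shows that the two kinds of trees have the same value. Efficient algorithms for majorizing measures and their dual trees are known \citep{BDOS21}. We include a short proof of the version that we need.

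\paragraph{\bf Small losses.}
For the uniform metric, the horizon in the regret bound can be replaced by a bound $L$ on the loss of the best expert. For general metrics this fails. When the losses are small on average, the right constraint on the shares is $\sum_k\theta_k\le1$, which leads to $\Gamma_{1/2}$. We prove that the optimal regret is $\Gamma_{1/2}+\sqrt{L\Gamma_{1/2}}$ for task systems, with $\ln n$ added to $\Gamma_{1/2}$ for experts. The lower bound splits losses recursively, in the spirit of the lower bounds for task systems of \citet{BBM06} and \citet{BCR23}. Our comparator is always a fixed point, and we make no claim about competitive ratios.

\paragraph{Outline.} Section~\ref{sec:model} sets up the problem and the two kinds of trees. Section~\ref{sec:horizon} gives the algorithm and its guarantee for a fixed horizon. Section~\ref{sec:small} treats small losses and task systems. Section~\ref{sec:lower} proves the matching lower bounds.

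\section{Model and definitions}\label{sec:model}

\subsection{Learning with movement costs}

Let $(X,d)$ be a metric space with $n\ge2$ points and diameter $D$. An oblivious adversary fixes a finite sequence of losses $\ell_1,\ell_2,\ldots$ on $X$. A randomized learner chooses points $x_1,x_2,\ldots$ and pays its \emph{loss} $\sum_t\ell_t(x_t)$ plus its \emph{movement} $\sum_{t\ge2}d(x_{t-1},x_t)$. Its \emph{regret} is its expected total cost minus $L^*=\min_x\sum_t\ell_t(x)$. We use two information models.
\begin{itemize}
\item[] {\bf Experts:} $\ell_t\in[0,1]^X$ is revealed after $x_t$ is chosen.
\item[] {\bf Task systems} \citep{BLS92}{\bf :} $\ell_t\in[0,\infty)^X$ is revealed before $x_t$ is chosen.
\end{itemize}
Let $\Reg_T$ be the minimax regret in the experts model over sequences of length $T$. Let $\Reg^{\rm exp}(L)$ and $\Reg^{\rm task}(L)$ be the minimax regrets in the two models over sequences of any length with $L^*\le L$. The learner knows the metric, and it knows $T$ or $L$.

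The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide universal constants only. Running times count arithmetic operations, including $\exp$ and $\ln$.

\subsection{Covering trees and packing trees}

All our trees are rooted, and their leaves are distinct points of $X$. An internal node $u$ has $N_u\ge2$ children. We write $X_u$ for the set of leaves below $u$, and $u\succ x$ if $u$ is an internal node on the path from the root to the leaf $x$.

\begin{definition}
A \emph{covering tree} $\cC$ is a tree whose leaf set is $X$. With $\Delta_u$ the diameter of $X_u$, its value is
\[
\val_p(\cC)=\max_x\Big(\sum_{u\succ x}(\Delta_u\ln N_u)^p\Big)^{1/p}.
\]
A \emph{packing tree} $\cP$ is a tree on a subset of $X$ with a width $w_u>0$ at each internal node. Leaves below different children of $u$ must be at distance at least $w_u$, and every internal child $v$ of $u$ must have $w_v\le w_u/2$. Its value is
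\[
\val_p(\cP)=\min_x\Big(\sum_{u\succ x}(w_u\ln N_u)^p\Big)^{1/p}.
\]
\end{definition}

Covering trees give algorithms and packing trees give adversaries. The following lemma, proved in Appendix~\ref{app:trees}, connects them.

\begin{lemma}\label{lem:duality}
Let $p\in[1/2,1]$. Every packing tree $\cP$ and every covering tree $\cC$ satisfy $\val_p(\cP)\lesssim\Gamma_p\lesssim\val_p(\cC)$. Moreover, one can find in polynomial time a pair with $\val_p(\cC)\lesssim\val_p(\cP)$.
\end{lemma}

A diametral pair and a star show that $D\lesssim\Gamma_p\lesssim D\ln n$. So our bounds recover the diameter bounds, and prescribing the learner's starting point would affect only the constants in the upper bounds. For the uniform metric, $\Gamma_p\asymp D\ln n$. A subset of a $k$-dimensional normed space can be split recursively into at most $9^k$ parts of half the diameter, which gives $\Gamma_p\lesssim kD$ however large $n$ is.

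\begin{example}\label{ex:tower}
Take a tree with $m$ levels of internal nodes, in which the nodes of level $k=1,\ldots,m$ have $2^{4^k}$ children. Put leaves that split at level $k$ at distance $4^{m-k}$. This is both a covering tree and a packing tree, so $\Gamma_p\asymp4^mm^{1/p}$, while $\ln n\asymp4^m$. Hence different exponents give different functionals. They differ here by powers of $m\asymp\log\log n$.

Now take disjoint clusters $k=1,\ldots,m$ of sizes $2^{4^k}$, and put distinct points of clusters $k\le k'$ at distance $4^{m-k}$. At every radius, the logarithms of the covering numbers of the two spaces agree up to a constant factor. But splitting off one cluster at a time gives a covering tree of value $O(4^m)$, so the second space has $\Gamma_p\asymp4^m$.
\end{example}

\section{The fixed-horizon setting}\label{sec:horizon}

In this section we give the algorithm behind our main theorem. The lower bound is Theorem~\ref{thm:lb1}.

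\begin{theorem}\label{thm:main}
For every finite metric space and every $T\ge1$,
\[
\Reg_T\asymp\min\Big\{T,\ \sqrt{T(\Gamma_{2/3}+\ln n)}\Big\}.
\]
The upper bound is attained by a polynomial-time learner.
\end{theorem}

We first construct a slowly moving curve of distributions in Section~\ref{sec:curve}. In Section~\ref{sec:sample} we turn it into a learner.

\subsection{A slowly moving curve}\label{sec:curve}

Let $W_1$ denote the earthmover distance between distributions on $(X,d)$. It is convenient to let the loss $\ell_t$ arrive at a constant rate during the time interval $(t-1,t]$.

\begin{lemma}\label{lem:curve}
Let $\cC$ be a covering tree, $p\in\{1/2,2/3\}$, $\Lambda=\val_p(\cC)$ and $\eta>0$. For any nonnegative losses $\ell_1,\ldots,\ell_T$ there are distributions $\pi_s$ on $X$, for $s\in[0,T]$, such that $\pi_s$ depends only on $\ell_1,\ldots,\ell_{\lceil s\rceil}$ and the following hold. Write $e(s)=\langle\pi_s,\ell_{\lceil s\rceil}\rangle$.
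\begin{enumerate}
\item[(a)] $\int_0^Te(s)\,ds\le L^*+\Lambda/\eta$, and $e$ is nonincreasing on each interval $(t-1,t]$.
\item[(b)] $W_1(\pi_a,\pi_b)\le\int_a^b\sigma(s)\,ds$ for $a\le b$. Here $\sigma(s)=\eta/4$ if $p=2/3$ and the losses lie in $[0,1]$, and $\sigma(s)=\eta\,e(s)$ if $p=1/2$.
\end{enumerate}
\end{lemma}

The curve is defined next, and the two parts of the lemma are proved after it.

\subsubsection{The algorithm}

\begin{definition}\label{def:alg}
Give each internal node $u$ a share $\theta_u$ and a temperature $\kappa_u$, where
\[
\theta_u=\Big(\frac{\Delta_u\ln N_u}{\Lambda}\Big)^{1-p},\qquad \kappa_u=\frac{\Delta_u}{\eta\,\theta_u}.
\]
At time $s$, compute the following.
\begin{enumerate}
\item For a leaf $x$, let $V_x(s)=\int_0^s\ell_{\lceil r\rceil}(x)\,dr$.
\item For an internal node $u$ with children $v$, let
\[
V_u=-\kappa_u\ln\Big(\frac1{N_u}\sum_ve^{-V_v/\kappa_u}\Big),\qquad q_v=\frac{e^{-V_v/\kappa_u}}{\sum_{v'}e^{-V_{v'}/\kappa_u}}.
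\]
\item Let $\pi_s$ be the law of the leaf reached by descending from the root with the probabilities $q_v$.
\end{enumerate}
\end{definition}

\paragraph{Design choices.} A high temperature makes a node slow to move but also slow to learn. The shares are chosen so that both effects can be summed along any path. Indeed, $\kappa_u\ln N_u=(\Delta_u\ln N_u)^p\Lambda^{1-p}/\eta$, so every leaf $x$ satisfies
\begin{equation}\label{eq:shares}
\sum_{u\succ x}\kappa_u\ln N_u\le\frac\Lambda\eta,\qquad
\sum_{u\succ x}\theta_u^2\le1\ \text{ if }p=\tfrac23,\qquad
\sum_{u\succ x}\theta_u\le1\ \text{ if }p=\tfrac12.
\end{equation}
The depth of the tree does not appear in these bounds.

\subsubsection{Loss}

Fix $s\in(t-1,t)$ and write $\ell=\ell_t$ and $\pi=\pi_s$. For a function $\phi$ on $X$, let $\bar\phi_u$ be its mean under $\pi$ conditioned on $X_u$. Sums over $(u,v)$ run over all parent--child pairs.

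\begin{proof}[Proof of Lemma~\ref{lem:curve}(a)]
We have $\dot V_u=\sum_vq_v\dot V_v$, so $\dot V_u=\bar\ell_u$ by induction from the leaves. All the $V_u$ start at zero, and therefore $\int_0^Te=V_{\rm root}(T)$. Each child $v$ of $u$ satisfies $V_u\le V_v+\kappa_u\ln N_u$. Apply this along the path to the best leaf and use \eqref{eq:shares} to get the first claim.

Next, $\dot q_v=-q_v(\bar\ell_v-\bar\ell_u)/\kappa_u$. By the product rule, every fixed $\phi$ satisfies
\begin{equation}\label{eq:deriv}
\frac{d}{ds}\langle\pi_s,\phi\rangle=-\sum_{(u,v)}\frac{\pi(X_v)}{\kappa_u}\,(\bar\ell_v-\bar\ell_u)(\bar\phi_v-c_u).
\end{equation}
The constants $c_u$ are arbitrary, because $\sum_v\pi(X_v)(\bar\ell_v-\bar\ell_u)=0$ for each $u$. Taking $\phi=\ell$ and $c_u=\bar\ell_u$ shows that $\dot e\le0$.
\end{proof}

\subsubsection{Movement}

\begin{proof}[Proof of Lemma~\ref{lem:curve}(b)]
Let $\phi$ be $1$-Lipschitz, and let $c_u$ be the midpoint of its range on $X_u$. Then $|\bar\phi_v-c_u|\le\Delta_u/2$, and \eqref{eq:deriv} is at most
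\[
\frac\eta2\sum_{(u,v)}\pi(X_v)\,\theta_u\,|\bar\ell_v-\bar\ell_u|
\]
in absolute value. By Kantorovich duality it suffices to bound this quantity by $\sigma(s)$.

Let $p=2/3$. By Cauchy--Schwarz, the sum is at most
\[
\Big(\sum_u\pi(X_u)\theta_u^2\Big)^{1/2}\Big(\sum_{(u,v)}\pi(X_v)(\bar\ell_v-\bar\ell_u)^2\Big)^{1/2}.
\]
The first factor is at most $1$ by \eqref{eq:shares}. By the law of total variance, the second is the standard deviation of $\ell$ under $\pi$, which is at most $1/2$.

Let $p=1/2$. The losses are nonnegative, so $\sum_vq_v|\bar\ell_v-\bar\ell_u|\le2\bar\ell_u$. The sum is therefore at most
\[
2\sum_u\pi(X_u)\theta_u\bar\ell_u=2\sum_x\pi(x)\ell(x)\sum_{u\succ x}\theta_u\le2e(s).\qedhere
\]
\end{proof}

\subsection{From the curve to a learner}\label{sec:sample}

In the experts model the learner must commit before it sees the loss. We account for this by adding one to all distances. Let $d^+(x,y)=d(x,y)+\one[x\ne y]$.

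\begin{lemma}\label{lem:experts}
For $p\in\{1/2,2/3\}$ and $\eta>0$ there is a polynomial-time learner in the experts model whose expected loss is at most $\int_0^T(e+\sigma)$ and whose expected movement is at most $\int_0^T\sigma$. Here $e$ and $\sigma$ are as in Lemma~\ref{lem:curve}, for a value $\Lambda\lesssim\Gamma_p+\ln n$ that does not depend on $\eta$.
\end{lemma}

\begin{proof}
Take the covering tree for $d$ from Lemma~\ref{lem:duality}. Replace each maximal subtree with $\Delta_u\le1$ by a star on its leaves. Passing to $d^+$ at most doubles the diameters of the remaining nodes, and a star contributes at most $(2\ln n)^p$ to a path. So the new tree has value $\Lambda\lesssim\Gamma_p+\ln n$ for $d^+$.

Apply Lemma~\ref{lem:curve} to this tree and the metric $d^+$. The learner plays $x_t\sim\pi_{t-1}$, and it draws $x_{t+1}$ given $x_t$ from an optimal coupling of $\pi_{t-1}$ and $\pi_t$. This gives the movement bound. Each $\ell_t$ is $1$-Lipschitz for $d^+$, so $\langle\pi_{t-1},\ell_t\rangle\le e(s)+\int_{t-1}^t\sigma$ for every $s\in(t-1,t]$. Integrating over $s$ gives the loss bound.
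\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
With $p=2/3$, the regret is at most $\Lambda/\eta+\eta T/2$. For $\eta=\sqrt{2\Lambda/T}$ this is $\sqrt{2\Lambda T}$. A learner that never moves has regret at most $T$.
\end{proof}

The theorem also settles the version in which movement is free but limited. For the uniform metric, with a hard cap on the number of switches, this version was studied by \citet{AT18}.

\begin{corollary}\label{cor:budget}
Suppose that the learner's expected movement must be at most $K>0$ on every sequence of length $T$. Then the minimax value of its expected loss minus $L^*$ is of order
\[
\min\Big\{T,\ \sqrt{T\ln n}+T\,\Gamma_{2/3}/K\Big\}.
\]
\end{corollary}

\begin{proof}
Write $\Gamma=\Gamma_{2/3}$, and note that scaling $d$ by $\lambda$ scales $\Gamma$ by $\lambda$. For the upper bound, apply Lemma~\ref{lem:experts} to $\lambda d$ with $\eta=\sqrt{(\ln n)/T}$ and $\lambda=\eta T/(4K)$. The movement in $d$ is at most $K$, and the excess loss is $O((\lambda\Gamma+\ln n)/\eta+\eta T)$.

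Conversely, let $R$ be the worst-case excess loss of a learner that respects the budget. Theorem~\ref{thm:main} for $\lambda d$ gives $R+\lambda K\ge c\min\{T,\sqrt{T\lambda\Gamma}\}$ for a universal $c>0$. For $\lambda=\min\{cT/(2K),\,c^2T\Gamma/(4K^2)\}$ the right side is at least $2\lambda K$. Hence $R\ge\lambda K\gtrsim\min\{T,T\Gamma/K\}$. Letting $\lambda\to0$ in Theorem~\ref{thm:main} gives $R\gtrsim\min\{T,\sqrt{T\ln n}\}$.
\end{proof}

\section{The small-loss setting}\label{sec:small}

We now bound the regret in terms of the loss of the best point. The same algorithm is optimal, with $p=1/2$. The lower bounds are Theorem~\ref{thm:lb2}.

\begin{theorem}\label{thm:small}
For every finite metric space and every $L\ge0$,
\[
\Reg^{\rm task}(L)\asymp\Gamma_{1/2}+\sqrt{L\,\Gamma_{1/2}},\qquad
\Reg^{\rm exp}(L)\asymp\Gamma_{1/2}+\ln n+\sqrt{L(\Gamma_{1/2}+\ln n)}.
\]
The upper bounds are attained by polynomial-time learners.
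\end{theorem}

\begin{proof}[Proof of the upper bounds]
In a task system, apply Lemma~\ref{lem:curve} with $p=1/2$ and the tree of Lemma~\ref{lem:duality}, so that $\Lambda\asymp\Gamma_{1/2}$. Play $x_t\sim\pi_t$, with optimal couplings between consecutive rounds. Since $e$ is nonincreasing within a round, the expected loss in round $t$ is at most $\int_{t-1}^te$. The expected total cost is therefore at most
\begin{equation}\label{eq:small}
(1+\eta)(L^*+\Lambda/\eta).
\end{equation}
In the experts model, Lemma~\ref{lem:experts} gives the bound $(1+2\eta)(L^*+\Lambda/\eta)$ with $\Lambda\lesssim\Gamma_{1/2}+\ln n$. In both cases take $\eta=\sqrt{\Lambda/(L+\Lambda)}$.
\end{proof}

On the first space of Example~\ref{ex:tower}, for large $T$ and $L$, the two theorems give
\[
\Reg_T\asymp2^mm^{3/4}\sqrt T\qquad\text{and}\qquad\Reg^{\rm exp}(L)\asymp2^mm\sqrt L.
\]
So the ratio $\Reg^{\rm exp}(T)/\Reg_T$ is not bounded by any universal constant.

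The guarantee of \citet{BB00} has the form $(1+\epsilon)L^*+O(D\ln n/\epsilon)$. We obtain the optimal additive term for each metric. We also obtain the cost of staying inside a shrinking set.

\begin{corollary}\label{cor:additive}
Let $X$ be a finite metric space.
\begin{enumerate}
\item[(a)] For $0<\epsilon\le1$, the least $A$ for which a task-system learner can guarantee expected cost $(1+\epsilon)L^*+A$ on all sequences is of order $\Gamma_{1/2}/\epsilon$.
\item[(b)] Suppose that nonempty sets $X\supseteq S_1\supseteq S_2\supseteq\cdots$, fixed in advance, are revealed online, and the learner must choose $x_t\in S_t$. The minimax expected movement is of order $\Gamma_{1/2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The upper bound is \eqref{eq:small}. Conversely, the guarantee implies $\epsilon L+A\ge c\sqrt{L\Gamma_{1/2}}$ for all $L$. Take $L=c^2\Gamma_{1/2}/(4\epsilon^2)$.

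(b) When $L^*=0$, a task-system learner can stay among the points that have had no loss so far. This gives the lower bound. For the upper bound, give loss $2D$ to the points outside $S_t$ and simulate the learner of Theorem~\ref{thm:small} with $L=0$. When it is outside $S_t$, play any point of $S_t$ instead. The loss $2D$ pays for the detour.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Both lower bounds use random losses on the leaves of a packing tree. We begin with the tools they share.

To \emph{draw signs} at a node, we group its children into fixed pairs. In each pair, a fair coin gives one child the sign $+1$ and the other $-1$. A leftover child gets its own fair sign. All coins are independent. The next lemma is a standard estimate, proved in Appendix~\ref{app:coins}. Throughout, $c_0=1/100$.

\begin{lemma}\label{lem:coins}
Draw signs $M\ge1$ times at a node with $N\ge2$ children, and let $S$ be the largest sum of signs of a paired child. Then $S\ge0$, and $S\ge\min\{M,c_0\sqrt{M\ln N}\}$ with probability at least $c_0$.
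\end{lemma}

The second tool says that a learner gains nothing from predictions that vary slowly over the space.

\begin{lemma}\label{lem:martingale}
Let $\ell_1,\ldots,\ell_T\in[0,1]^X$ be random losses that equal $1$ outside a nonempty set $X'$. Let $(\cG_t)$ be a filtration, independent of the learner's coins, such that $\ell_t$ is $\cG_{t+1}$-measurable and $\cG_t$ contains all losses seen before $x_t$ is chosen. For a constant $m$ and $x\in X'$, put
\[
H_t(x)=\E\Big[\sum_{s=t}^T(\ell_s(x)-m)\ \Big|\ \cG_t\Big].
\]
Suppose that $|H_t(x)-H_t(y)|\le d(x,y)/2$ for all $t$ and all $x,y\in X'$. Then for every stopping time $\tau\in\{1,\ldots,T+1\}$, the expected cost of the first $\tau-1$ rounds is at least
\[
m\,\E[\tau-1]-\E\|H_1\|_\infty-\E\|H_\tau\|_\infty.
\]
\end{lemma}

\begin{proof}
Fix the learner's coins. Let $y_t$ be the last point of $X'$ that it has visited by round $t$. Before the first such visit, let $y_t$ be a point of $X'$ nearest to $x_1$. On every prefix, the sequence $(y_t)$ has no more loss than $(x_t)$, and by the triangle inequality it has at most twice the movement. Modify it so that it makes no move in round $\tau$ or later. This keeps $y_t$ measurable with respect to $\cG_t$. Define
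\[
Q_t=\sum_{s<t}\Big(\ell_s(y_s)-m+\tfrac12d(y_s,y_{s+1})\Big)+H_t(y_t).
\]
The Lipschitz condition gives $Q_{t+1}-Q_t\ge\ell_t(y_t)-m+H_{t+1}(y_t)-H_t(y_t)$. The right side has conditional mean zero given $\cG_t$. So $Q$ is a submartingale, and $\E Q_\tau\ge\E Q_1$ gives the claim.
\end{proof}

Finally, suppose that the internal nodes of a tree carry weights whose sum along every root--leaf path is at least $1$. We \emph{trim} the weights by going down the tree and replacing each weight by the minimum of itself and the amount that its ancestors leave to reach $1$. Afterwards every path sums to exactly $1$.

\subsection{Fixed horizon}

\begin{theorem}\label{thm:lb1}
$\Reg_T\gtrsim\min\{T,\sqrt{T(\Gamma_{2/3}+\ln n)}\}$.
\end{theorem}

\begin{proof}
The term $\ln n$ is classical. In each round, draw signs $\varepsilon_x$ at a star on $X$ and use the losses $(1-\varepsilon_x)/2$. Every learner has expected loss $T/2$. By Lemma~\ref{lem:coins}, $T/2-\E L^*\gtrsim\min\{T,\sqrt{T\ln n}\}$.

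By Lemma~\ref{lem:duality}, it remains to prove $\Reg_T\gtrsim\sqrt{T\Lambda}$ for $\Lambda=\min\{T,\val_{2/3}(\cP)\}$ and any packing tree $\cP$.

\emph{The instance.} Trim the weights $(w_u\ln N_u/\Lambda)^{2/3}$, and call the results $a_u^2$, with $a_u\ge0$. Thus
\[
\sum_{u\succ x}a_u^2=1\ \text{ for every leaf }x,\qquad a_u^3\Lambda\le w_u\ln N_u.
\]
Node $u$ divides the $T$ rounds into consecutive blocks of length
\[
b_u=\max\Big\{1,\Big\lceil\frac{a_u^2\Lambda}{2\ln N_u}\Big\rceil\Big\},
\]
the last of which may be shorter. Note that $a_u(b_u-1)\le w_u/2$. The node draws signs once per block. Let $\varepsilon_v(t)$ be the sign of its child $v$ in round $t$. Set $g_{\rm root}(t)=0$ and
\[
g_v(t)=g_u(t)+a_u\,\varepsilon_v(t)\,\one\big[|g_u(t)|<3\big].
\]
Since $a_u\le1$, we always have $|g_v(t)|\le4$. A leaf $x$ gets the loss $\ell_t(x)=\frac12-\frac18g_x(t)\in[0,1]$. All other points get loss $1$.

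\emph{The learner's cost.} Apply Lemma~\ref{lem:martingale} with $X'$ the set of leaves, $m=1/2$ and $\tau=T+1$. Let $\cG_t$ be generated by the signs of all blocks that began before round $t$. Write $H_t(x)$ as a sum of contributions from the nodes $u\succ x$.

The indicator in the increment at $u$ depends only on signs drawn at proper ancestors of $u$. So a block of $u$ that begins in round $t$ or later contributes zero. At most $b_u-1$ of the rounds $s\ge t$ belong to a block that began earlier. Hence $u$ contributes at most $w_u/16$ in absolute value.

Let $u$ be the lowest common ancestor of leaves $x$ and $y$. Nodes above $u$ contribute equally to $H_t(x)$ and $H_t(y)$. The widths halve along paths, so $|H_t(x)-H_t(y)|\le w_u/4\le d(x,y)/2$. Also $H_1=H_{T+1}=0$. Thus every learner has expected cost at least $T/2$.

\emph{The best leaf.} Node $u$ has $M_u=\lceil T/b_u\rceil$ blocks. Its \emph{favorite} is the paired child with the largest sum of the $M_u$ signs, with ties broken by a fixed order. This rule is symmetric in the blocks, so each sign of the favorite has the same mean $\beta_u$. By Lemma~\ref{lem:coins},
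\[
\beta_u\ge c_0\min\big\{1,\ c_0\sqrt{(\ln N_u)/M_u}\big\}.
\]
If $a_u>0$, then $M_u\le1+2T\ln N_u/(a_u^2\Lambda)\le4T\ln N_u/(a_u^2\Lambda)$, because $\Lambda\le T$. It follows that $\beta_u\ge\gamma a_u$, where $\gamma=\frac12c_0^2\sqrt{\Lambda/T}$. Consequently $\sum_{u\succ x}a_u\beta_u\ge\gamma$ for every leaf $x$.

Follow the favorites from the root to a leaf $x^*$, revealing all the signs drawn at a node when we reach it. These are independent of the signs revealed earlier. Fix a round $t$ and write $g_{x^*}(t)=Z+A$, where
\[
A=\sum_{u\succ x^*}a_u\beta_u\one\big[|g_u(t)|<3\big]\ge0.
\]
Then $Z$ is the final value of a martingale started at zero, and $\E Z^2\le\E\sum_{u\succ x^*}a_u^2=1$. So $|Z|<3/2$ with probability at least $5/9$.

On this event $A\ge\gamma$. This is clear if all the indicators equal one. Otherwise $|Z+A|\ge3$, which forces $A\ge3/2$. Hence $\E g_{x^*}(t)=\E A\ge\gamma/2$. Summing over rounds gives $\E L^*\le T/2-\gamma T/16$, and the expected regret is at least $c_0^2\sqrt{T\Lambda}/32$.
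\end{proof}

\subsection{Small losses}

In the next construction a node passes its loss on to its children multiplicatively. Its blocks are measured in accumulated loss rather than in rounds.

\begin{theorem}\label{thm:lb2}
The lower bounds in Theorem~\ref{thm:small} hold. For task systems they hold even when the losses lie in $[0,1]$.
\end{theorem}

\begin{proof}
We first treat task systems, and begin by showing that $\Reg^{\rm task}(L)\ge D/2$. Start with a round of zero losses. Then choose one point of a diametral pair uniformly at random, and give loss $1$ to all other points for $\lceil D\rceil$ rounds. Here $L^*=0$. The learner either travels to the chosen point or pays at least $D$, so its expected cost is at least $D/2$.

Now let $\cP$ be a packing tree of height $h$, and let $\Lambda=\val_{1/2}(\cP)$.

\emph{The instance.} Put $c_1=c_0^2/32$ and $U=(\sqrt L+c_1\sqrt\Lambda)^2$. Choose $T$ so large that $\delta=U/T$ satisfies $2^h\delta\le\min\{1,\min_uw_u/16\}$. We define losses for all nodes, from the top down. The root has loss $\delta$ in each of the $T$ rounds. A node at depth $k$ will have loss $0$ or $2^k\delta$ in each round.

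For an internal node $u$ at depth $k$, choose a multiple $b_u$ of $2^k\delta$ in $[w_u/16,w_u/8]$. Divide the rounds in which $u$ has positive loss into consecutive blocks, each of total loss $b_u$. The last block may be incomplete. Draw signs once per block, and give each child $v$ the loss
\[
\ell_t(v)=(1+\varepsilon_v(t))\,\ell_t(u).
\]
Points that are not leaves get loss $1$.

Let $\tau$ be the first round after which all leaves have total loss greater than $L$, or $T+1$ if there is no such round. The adversary presents only the first $\tau-1$ rounds. This sequence is independent of the learner and has $L^*\le L$.

\emph{The learner's cost.} Apply Lemma~\ref{lem:martingale} with $m=\delta$. Let $\cG_t$ be generated by the signs of all blocks that began in round $t$ or earlier, so that $\tau$ is a stopping time. For a leaf $x$,
\[
\ell_s(x)-\delta=\sum_{u\succ x}\varepsilon_v(s)\,\ell_s(u),
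\]
where $v$ is the child of $u$ on the path to $x$.

Condition on $\cG_t$ and on all signs drawn at proper ancestors of $u$. This fixes the losses of $u$ and its blocks, while the signs of the blocks of $u$ that have not yet begun remain fair. So only the current block contributes to $H_t(x)$, and it contributes at most $b_u\le w_u/8$ in absolute value.

As before, the contributions above the lowest common ancestor $u$ of $x$ and $y$ cancel. Hence $|H_t(x)-H_t(y)|\le w_u/2\le d(x,y)/2$. Also $\|H_t\|_\infty\le D/4$. The expected cost is therefore at least $\delta\,\E[\tau-1]-D/2$.

In every round, the losses of two paired children average to the loss of their parent. Thus $L^*\le\delta(\tau-1)$ always. If $\tau=T+1$, then $\delta(\tau-1)-L^*\ge U-L$. We conclude that
\begin{equation}\label{eq:lb2}
\Reg^{\rm task}(L)\ge\Pr[\tau=T+1]\,(U-L)-D/2.
\end{equation}

\emph{The best leaf.} Let $Z_u$ be the total loss of $u$ over all $T$ rounds. Descend from the root, always moving from $u$ to a child $v$ with the least total loss. By pairing, $Z_v\le Z_u$. Call the step \emph{good} if
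\[
\sqrt{Z_v}\le\Big(\sqrt{Z_u}-\frac{c_0}8\sqrt{w_u\ln N_u}\Big)_+.
\]
We claim that, given the signs drawn at the proper ancestors of $u$, the step is good with probability at least $c_0/2$.

Let $M=\lfloor Z_u/b_u\rfloor$ be the number of complete blocks. If $M=0$, then some child has no loss and the step is good. Otherwise apply Lemma~\ref{lem:coins} to the complete blocks, and pass to the partner of the child with the largest sum. With probability at least $c_0$, its signs sum to at most $-\min\{M,c_0\sqrt{M\ln N_u}\}$. Independently, with probability at least $1/2$ it receives no loss from an incomplete block. When both events occur,
\[
Z_v\le\big(Mb_u-c_0b_u\sqrt{M\ln N_u}\big)_+ .
\]
Taking square roots gives $\sqrt{Z_v}\le(\sqrt{Mb_u}-\frac{c_0}2\sqrt{b_u\ln N_u})_+$. The claim follows from $Mb_u\le Z_u$ and $b_u\ge w_u/16$.

Trim the weights $\sqrt{w_u\ln N_u/\Lambda}$, and let $G$ be the total trimmed weight of the good steps. Then $G\le1$, and the claim gives $\E G\ge c_0/2$. So $G\ge c_0/4$ with probability at least $c_0/4$. On this event the leaf $x^*$ that we reach satisfies
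\[
\sqrt{Z_{x^*}}\le\big(\sqrt U-c_1\sqrt\Lambda\big)_+=\sqrt L,
\]
and hence $\tau=T+1$.

Add \eqref{eq:lb2} to the bound $\Reg^{\rm task}(L)\ge D/2$. This gives
\[
2\,\Reg^{\rm task}(L)\ge\frac{c_0}4\Big(2c_1\sqrt{L\Lambda}+c_1^2\Lambda\Big).
\]
Lemma~\ref{lem:duality} completes the proof for task systems.

\emph{The experts model.} All the losses above lie in $[0,1]$, and a learner in the experts model has less information. So the same bound holds for $\Reg^{\rm exp}(L)$, and it remains to prove $\Reg^{\rm exp}(L)\gtrsim\ln n+\sqrt{L\ln n}$.

Start with $2^{\lfloor\log_2n\rfloor}$ live points. In each round kill a random half of them, until one remains, and give loss $1$ to every point that is not live. Then $L^*=0$, and the expected loss of any learner is at least $\frac12\lfloor\log_2n\rfloor$. This suffices when $L<\max\{1,\ln n\}$. For larger $L$, Theorem~\ref{thm:lb1} gives $\Reg^{\rm exp}(L)\ge\Reg_{\lfloor L\rfloor}\gtrsim\sqrt{L\ln n}$.
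\end{proof}

\appendix

\section{Deferred proofs for the tree constructions}\label{app:trees}

\begin{proof}[Proof of Lemma~\ref{lem:duality}]
\emph{A covering tree gives a measure.} Let $\mu$ split its mass equally among the children of every node of $\cC$. The ball $B(x,r)$ contains $X_u$ for the highest node $u$ on the path to $x$ whose diameter is at most $r$. Hence
\[
\ln\frac1{\mu(B(x,r))}\le\sum_{u\succ x}\one[\Delta_u>r]\,\ln N_u.
\]
Since $z\mapsto z^p$ is subadditive, integration gives $\Gamma_p^p\le\val_p(\cC)^p/p$.

\emph{A packing tree bounds every measure.} Fix $\mu$. At a node $u$ of $\cP$, the open $w_u/2$-neighborhoods of the children's leaf sets are disjoint. So one of them has mass at most $1/N_u$. Descend to that child, and continue to a leaf $x$. Then $\mu(B(x,r))\le1/N_u$ for all $u\succ x$ and $r\in[w_u/4,w_u/2)$. These intervals are disjoint. The integral in \eqref{eq:gamma} is therefore at least $4^{-p}(\ln2)\val_p(\cP)^p$.

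\emph{Building a packing tree.} Let $\rho_j=16^j$ and $\omega_j=\rho_{j-1}/4$. Let $j_0$ be the largest integer with $\rho_{j_0}$ below the minimum distance, and let $J$ be the smallest integer with $\rho_J\ge D$. For each point $z$ and each $j\le J$ we define a number $f_j(z)$ and a tree $\cP_j(z)$. For $j\le j_0$, let $f_j(z)=0$ and let $\cP_j(z)$ be the single leaf $z$.

For $j>j_0$, scan $B(z,\rho_j)$ in nonincreasing order of $f_{j-2}$. Keep a point if its distance from every point kept so far exceeds $\rho_{j-1}/2$. Call the kept points $s_1,s_2,\ldots$, and set
\[
f_j(z)=\max_m\big\{f_{j-2}(s_m)+(\omega_j\ln m)^p\big\}.
\]
Let $m$ attain the maximum. If $m=1$, let $\cP_j(z)=\cP_{j-2}(s_1)$. Otherwise place a new root of width $\omega_j$ above $\cP_{j-2}(s_1),\ldots,\cP_{j-2}(s_m)$.

By induction, the leaves of $\cP_j(z)$ lie in $B(z,2\rho_j)$ and its widths are at most $\omega_j$. Leaves in different subtrees of a new root are more than $\rho_{j-1}/2-4\rho_{j-2}=\omega_j$ apart. So $\cP_j(z)$ is a packing tree, and $\val_p(\cP_j(z))^p\ge f_j(z)$.

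We need one more property of the scan. Suppose that $t_1,\ldots,t_i\in B(z,\rho_j)$ are pairwise more than $\rho_{j-1}$ apart and all have $f_{j-2}\ge\lambda$. Each of them is within $\rho_{j-1}/2$ of a kept point with $f_{j-2}\ge\lambda$, and these kept points are distinct. Therefore
\begin{equation}\label{eq:growth}
f_j(z)\ge\lambda+(\omega_j\ln i)^p.
\end{equation}
Let $\cP$ have the largest value among all the trees $\cP_J(z)$ and $\cP_{J-1}(z)$ and the tree of width $D$ on a diametral pair.

\emph{Building partitions.} We construct nested partitions in which each cell of level $j$ has a center $z$ in the cell and lies in $B(z,\rho_j)$. The only cell of level $J$ is $X$, with an arbitrary center.

Split a cell $A$ of level $j>j_0$ as follows. For $i=1,2,\ldots$, let $t_i$ maximize $f_{j-2}$ among the unassigned points of $A$. Let $A_i$ consist of the unassigned points of $A$ within distance $\rho_{j-1}$ of $t_i$. This is a cell of level $j-1$ with center $t_i$ and \emph{label} $i$. The cells of level $j_0$ are singletons.

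Fix $x\in X$. Let $z_j$ be the center of its cell of level $j$, with $z_j=x$ for $j<j_0$. Let $i_j$ be the label of its cell of level $j-1$. The point $z_{j-2}$ lies in that cell, so it was still unassigned when each of $t_1,\ldots,t_{i_j}$ was chosen. We may thus apply \eqref{eq:growth} with $\lambda=f_{j-2}(z_{j-2})$, and obtain
\[
(\omega_j\ln i_j)^p\le f_j(z_j)-f_{j-2}(z_{j-2}).
\]
Summing over $j_0<j\le J$ gives
\begin{equation}\label{eq:labels}
\sum_j(\omega_j\ln i_j)^p\le f_J(z_J)+f_{J-1}(z_{J-1})\le2\val_p(\cP)^p.
\end{equation}

\emph{Building the covering tree.} Let group $0$ consist of the labels $1$ and $2$. For $k\ge1$, let group $k$ consist of the labels in $(2^{2^{k-1}},2^{2^k}]$. Represent a cell of level $j$ by a chain of nodes $u_0,u_1,\ldots$. The children of $u_k$ are the subcells whose labels are in group $k$, together with $u_{k+1}$ if further subcells exist. Contract nodes that have only one child, and call the result $\cC$.

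Each $u_k$ has diameter at most $2\rho_j$ and $\ln N_{u_k}\le2^{k+1}$. A label $i$ in group $k$ satisfies $2^k\lesssim1+\ln i$. Summing a geometric series, the chain at level $j$ contributes $O(\rho_j^p(1+(\ln i_j)^p))$ to the path to $x$. Finally, $\sum_{j\le J}\rho_j^p\lesssim D^p\lesssim\val_p(\cP)^p$. Together with \eqref{eq:labels}, this gives $\val_p(\cC)\lesssim\val_p(\cP)$.

Each level takes time polynomial in $n$, and the number of levels is logarithmic in the ratio of the largest to the smallest distance.
\end{proof}

\section{Deferred proofs for the lower bounds}\label{app:coins}

\begin{proof}[Proof of Lemma~\ref{lem:coins}]
Paired children have opposite sums, so $S\ge0$. Choose one child from each of the $\lfloor N/2\rfloor\ge N/3$ pairs. Their sums are independent. Put $k=\lceil(\ln N)/4\rceil$ and consider one of these sums.

If $M\le k$, the sum equals $M$ with probability $2^{-M}\ge e^{-3k}$. If $M>k$, split the signs into $k$ groups, each of size at least $M/(2k)$. A sum of $r$ fair signs has second moment $r$ and fourth moment at most $3r^2$. By the Paley--Zygmund inequality and symmetry, it is at least $\sqrt r/2$ with probability at least $3/32\ge e^{-3}$. So with probability at least $e^{-3k}$, the whole sum is at least
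\[
\frac k2\sqrt{\frac M{2k}}\ge\sqrt{\frac{M\ln N}{32}}.
\]
In both cases each chosen child reaches the threshold of the lemma with probability at least $e^{-3k}\ge e^{-3}N^{-3/4}$. At least one of them does so with probability at least $1-\exp(-e^{-3}/3)\ge c_0$.
\end{proof}

\end{document}
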